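\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{innerthm}{Theorem}
\newenvironment{custtheo}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hF}{h_{\mathrm{F}}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}

\title{Bounding heights of Belyi curves by locating critical values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem of \textsc{Javanpeykar} bounds the \textsc{Faltings} height of a curve by a constant times the sixth power of its \textsc{Belyi} degree.
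This paper shows that the optimal exponent is two.
It also proves a quantitative \textsc{Riemann} existence theorem that is polynomial in the degree and linear in the height of the branch points.
The upper bounds come from extending to arbitrary genus a sharp $p$-adic estimate of \textsc{Rivera-Letelier} on the position of critical values.
\end{abstract}

\maketitle

\section{Introduction}

All curves in this paper are smooth, projective, geometrically connected, and defined over a field of characteristic zero.
A \emph{cover} is a nonconstant rational function~$\beta$ on a curve~$X$, viewed as a map onto~$\PP^1$.
It is a \emph{\textsc{Belyi} map} if its critical values lie in $\{0,1,\infty\}$.

\textsc{Belyi} \cite{Bel79} showed that every curve over~$\Qb$ carries such a map.
The least possible degree is the \emph{\textsc{Belyi} degree} of the curve.
Only finitely many curves have \textsc{Belyi} degree at most~$d$, and the problem is to determine how large their heights can be.
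For the stable \textsc{Faltings} height~$\hF(X)$ of a curve~$X$ of genus $g\ge1$ and \textsc{Belyi} degree~$d$, \textsc{Javanpeykar} \cite[Theorem~1.1.1]{Jav14} proved
\begin{equation}\label{eq:jav}
\hF(X)\le 13\cdot10^6\,g\,d^5.
\end{equation}
The \textsc{Riemann}--\textsc{Hurwitz} formula gives $g\le(d-1)/2$, so this bound has order~$d^6$.
In the other direction, the modular curves~$X_0(N)$, for~$N$ squarefree and prime to~$6$, have height of order $d\log d$ \cite{JK09}.
To our knowledge, neither exponent has been improved.

The first theorem leads to the true order of growth, which is neither of these.
For each positive integer~$d$, write
\begin{equation}
L(d):=\lcm(1,\ldots,d).
\end{equation}
Then $\log L(d)<1.04\,d$ \cite{RS62}, and $\log L(d)\sim d$ by the prime number theorem.

\begin{theoalph}\label{t:A}
If a curve~$X$ over~$\Qb$ of genus $g\ge1$ carries a \textsc{Belyi} map of degree~$d$, then
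\begin{equation}
\hF(X)<g\log L(d).
\end{equation}
\end{theoalph}

The hyperelliptic curves of \S\ref{ss:large} attain this bound up to a constant factor.
Combining them with Theorem~\ref{t:A} solves the problem above.

\begin{coro}\label{c:order}
Let~$\mathfrak h(d)$ be the largest \textsc{Faltings} height of a curve of positive genus and \textsc{Belyi} degree at most~$d$.
As $d\to+\infty$,
\begin{equation}
\left(\tfrac1{64}-o(1)\right)d^2\le\mathfrak h(d)\le\left(\tfrac12+o(1)\right)d^2.
\end{equation}
\end{coro}

\textsc{Javanpeykar} also bounded the self-intersection~$e(X)$ of the dualizing sheaf, the stable discriminant~$\Delta(X)$, and the delta invariant~$\delta(X)$.
His upper bounds have orders $gd^5$, $g^2d^5$, and~$gd^5$, respectively.
All three can be lowered to~$gd$, and for~$\Delta(X)$ the examples of \S\ref{ss:large} again attain this order.

\begin{coro}\label{c:arakelov}
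In the setting of Theorem~\ref{t:A}, each of $e(X)$, $\Delta(X)$, and~$\delta(X)$ is at most $12g(\log L(d)+1)$.
\end{coro}

The next two results allow arbitrary branch points.
Let~$h$ be the absolute logarithmic \textsc{Weil} height.
For a cover~$\beta$ over~$\Qb$ whose set of finite critical values is~$B$, write
\begin{equation}\label{eq:mH}
m:=\#B\quad\text{and}\quad H:=\sum_{b\in B}h(b).
\end{equation}

\begin{theoalph}\label{t:B}
If~$\beta$ is a cover of degree~$d$ on a curve~$X$ over~$\Qb$ of genus $g\ge1$, then
\begin{equation}
\hF(X)<g\left(\log L(d)+H+m\log2\right).
\end{equation}
\end{theoalph}

The term~$gH$ is optimal up to a constant factor, see \S\ref{ss:branch}.
The corresponding bound in \cite[\S6]{Jav14}, which proved a conjecture of \textsc{Edixhoven}, \textsc{de Jong}, and \textsc{Schepers} \cite{EJS10}, is exponential in the height of the branch points.

A quantitative \textsc{Riemann} existence theorem asks for more, namely an equation of small height for the cover.

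\begin{theoalph}\label{t:C}
There is an absolute and effectively computable constant~$C$ with the following property.
Let~$\beta$ be a cover of degree $d\ge2$ on a curve~$X$ of genus $g\ge0$, both defined over a number field~$F$.
Then there are an extension~$F'$ of~$F$ of degree at most~$d$, a function~$y$ with $F'(X)=F'(\beta,y)$, and~$f$ in $F'[T,Y]$ with $f(\beta,y)=0$, such that~$f$ is monic of degree~$d$ in~$Y$, has degree at most $d(m+2)$ in~$T$, and satisfies
\begin{equation}
h(f)\le C\,d\,(g+d)^2\,(d+m^2+H).
\end{equation}
\end{theoalph}

\textsc{Bilu} and \textsc{Strambi} \cite{BS10} obtained an equation of height at most
\[
\left(2(g+1)d^2\right)^{10gd+12d}(h_B+1),
\]
where~$h_B$ is the affine height of the vector of finite critical values.
Since $H\le mh_B$ and $m\le2g+2d-2$, Theorem~\ref{t:C} replaces the exponential factor by a constant times $(g+d)^5$.

These theorems rest on one local estimate.
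Let~$K$ be an algebraically closed field, complete for a nontrivial ultrametric norm.
The holomorphic differentials on a curve over~$K$ carry a norm~$\|\cdot\|$, whose unit ball consists of those that extend to a semistable model, see \S\ref{ss:norms}.

\begin{theoalph}\label{t:D}
Let~$\beta$ be a cover of degree~$d$ on a curve~$X$ over~$K$.
Suppose that~$x$ in~$X(K)$ is not a pole of~$\beta$, and that~$\omega$ is a holomorphic differential not vanishing at~$x$.
Then some finite critical value~$b$ of~$\beta$ satisfies
\begin{equation}
|b-\beta(x)|\le|L(d)|^{-1}\left|\frac{\dd\beta}{\omega}(x)\right|\,\|\omega\|.
\end{equation}
\end{theoalph}

This is the higher genus counterpart of \textsc{Rivera-Letelier}'s estimate for rational maps \cite[Theorem~C]{Riv26}, whose constant $\min\{|n|:1\le n\le d\}$ is equal to~$|L(d)|$.

\subsection{Notes and references}
The idea taken from \cite{Riv26} is that, over a disk free of critical values, a derivative can fall short of the size predicted by the geometry only through wild ramification, and that the loss is a \emph{single} factor~$|L(d)|$.
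There it is used to find critical points in $p$-adic basins of attraction.
Here it is multiplied over all primes, which produces the integer~$L(d)$.
An earlier estimate of \textsc{Benedetto}, \textsc{Ingram}, \textsc{Jones}, and \textsc{Levy} \cite[Theorem~1.4]{BIJL14} has the factor $|L(d)|^{d}$, and a constant of that size would only give~$gd^2$ in Theorem~\ref{t:A}.

The pointwise bound on the loss, Lemma~\ref{l:defect} below, is not new.
For rational maps it is due to \textsc{Favre} and \textsc{Rivera-Letelier} \cite[Proposition~3.4]{FR25}, and the proof given here follows that of \cite[Lemma~2.2]{Riv26}.
It can also be read as a bound on a different, as in the work of \textsc{Cohen}, \textsc{Temkin}, and \textsc{Trushin} \cite{CTT16} and in the estimate of \textsc{Lenstra} used in \cite[\S4]{Jav14}.

The passage from local to global estimates is an instance of \textsc{Bost}'s slope method \cite{Bos96}.
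In contrast with the proof of~\eqref{eq:jav}, it needs no estimate for \textsc{Green} functions.

The polynomials in \S\ref{ss:large} are classical, and their reductions were studied in \cite{ABE18}.
Lemma~\ref{l:twins} is a simple case of the known description of the reduction of hyperelliptic curves by clusters of roots \cite{DDMM23}.

Two limitations should be noted.
In the examples the genus is comparable to~$d$, and we do not know whether Theorem~\ref{t:A} has the right order for fixed~$g$.
Also, the equation in \cite{BS10} has degree only $g+1$ in~$T$ and comes with a bound for a discriminant, which Theorem~\ref{t:C} does not provide.

\subsection{Strategy and organization}
The norms and heights in use are recalled in \S\ref{s:prelim}.
In \S\ref{s:local}, Theorem~\ref{t:D} is strengthened to Theorem~\ref{t:D'}, which also controls higher derivatives.
Its proof estimates $\omega/\dd\beta$ above the boundary of a disk without critical values, and the maximum principle carries the estimate to the center.
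This replaces the count of slopes in \cite{Riv26} and is insensitive to the genus.

In \S\ref{s:global}, Theorems~\ref{t:A} and~\ref{t:B} are obtained from Theorem~\ref{t:A'}, which takes the monodromy group into account.
The local estimate bounds, at every place, the linear form that evaluates a differential at a point.
The product formula for a determinant of~$g$ such forms then bounds the height.
For Theorem~\ref{t:C}, the values at~$g$ points give way to derivatives at one point of an auxiliary double cover.

The lower bounds are in \S\ref{s:examples}.
They come from hyperelliptic curves with many pairs of branch points that are $p$-adically close, for a positive proportion of the primes~$p$ up to~$d$.

\section{Preliminaries}\label{s:prelim}

\subsection{Norms of differentials}\label{ss:norms}
Let~$X$ be a curve over a field~$K$ as in Theorem~\ref{t:D}.
A \emph{type~II point}~$\xi$ of~$X$ is an absolute value~$|\cdot|_\xi$ on~$K(X)$ that extends the norm of~$K$ and whose residue field is transcendental over that of~$K$.
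Its value group is~$|K^\times|$, and it corresponds to a component of the special fiber of some semistable model of~$X$ \cite{BPR13}.
Let~$\omega_\xi$ generate the relative dualizing sheaf at the generic point of that component.
For a rational differential~$\omega$, define
\[
\|\omega\|_\xi:=|\omega/\omega_\xi|_\xi
\quad\text{and}\quad
\|\omega\|:=\sup_\xi\|\omega\|_\xi.
\]
These quantities do not depend on the choices; see \cite{Tem16} for a general theory.
All semistable models have the same global sections of the dualizing sheaf.
Hence these sections form the unit ball of~$\|\cdot\|$ in $H^0(X,\Omega^1)$.

For a curve over~$\C$ and a holomorphic differential~$\omega$, define instead
\[
\|\omega\|^2:=\frac i2\int_{X(\C)}\omega\wedge\overline\omega.
\]
In both cases, automorphisms of~$X$ preserve the norm.

\subsection{Heights and Arakelov invariants}\label{ss:heights}
For a place~$v$ of a number field~$F$, let~$|\cdot|_v$ extend the usual or the $p$-adic absolute value of~$\Q$, let~$\C_v$ be a completed algebraic closure of~$F_v$, and let $n_v:=[F_v:\Q_v]/[F:\Q]$.
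A sum~$\sum_v$ always runs over the places of a number field so large that the objects involved are defined over it and the curves involved have semistable reduction.
The height of a projective point is $\sum_vn_v\log\max_j|a_j|_v$, and the height of a polynomial is that of its vector of coefficients.

Let~$X$ be a curve over~$\Qb$ of genus $g\ge1$.
By \S\ref{ss:norms}, each place~$v$ gives a norm~$\|\cdot\|_v$ on the holomorphic differentials over~$\C_v$.
When~$v$ is finite, call a basis \emph{orthonormal} if it is a basis of the unit ball.
At every place, give norm one to the exterior product of an orthonormal basis.
Then, for every basis $\omega_1,\ldots,\omega_g$ of $H^0(X,\Omega^1)$,
\begin{equation}\label{eq:faltings}
\hF(X)=-\sum_vn_v\log\|\omega_1\wedge\cdots\wedge\omega_g\|_v.
\end{equation}
This is the normalization of \cite{Fal84,Jav14}.
For linear forms $\ell_1,\ldots,\ell_g$ with operator norms~$\|\ell_j\|_v$, \textsc{Hadamard}'s inequality and its ultrametric version give
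\begin{equation}\label{eq:hadamard}
|\det(\ell_j(\omega_k))|_v\le\|\omega_1\wedge\cdots\wedge\omega_g\|_v\prod_{j=1}^g\|\ell_j\|_v.
\end{equation}

The invariants $e(X)$, $\Delta(X)$, and~$\delta(X)$ are normalized as in \cite[\S2]{Jav14}; in particular,~$\delta(X)$ is an average over complex embeddings.
For $g\ge2$,
\begin{equation}\label{eq:skeleton}
\Delta(X)=\sum_{v\text{ finite}}n_v\operatorname{length}(\Gamma_v),
\end{equation}
where~$\Gamma_v$ is the minimal skeleton of the \textsc{Berkovich} curve of~$X$ over~$\C_v$, and an annulus $\{r<|z|<r'\}$ has length $\log(r'/r)$.

The following results are used without proof.
\textsc{Bost}'s lower bound, see \cite[\S2.4]{Jav14} and the appendix of \cite{GR14}, implies
\begin{equation}\label{eq:bost}
\hF(X)\ge-g\log(2\pi).
\end{equation}
The arithmetic \textsc{Noether} formula \cite{Fal84,MB89} states that
\begin{equation}\label{eq:noether}
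12\hF(X)=e(X)+\Delta(X)+\delta(X)-4g\log(2\pi).
\end{equation}
Here $\Delta(X)\ge0$, and $e(X)\ge0$ by \cite{Fal84}.
Finally, \textsc{Wilms} \cite{Wil17} proved $\delta(X)>-2g\log(2\pi^4)$.
Since $\log(64\pi^{12})<18$, it follows that
\begin{equation}\label{eq:wilms}
e(X)+\Delta(X)\le12\hF(X)+18g.
\end{equation}

\section{Locating critical values of covers}\label{s:local}

The goal of this section is a stronger form of Theorem~\ref{t:D}, together with its complex analogue.
For a cover~$\beta$ of degree~$d$ with geometric monodromy group~$G$, write
\begin{equation}
\Lambda(\beta):=\gcd(\#G,L(d)).
\end{equation}
For a rational differential~$\omega$ and an integer $k\ge0$, write
\[
\omega^{(k)}:=\left(\frac{\dd}{\dd\beta}\right)^k\frac{\omega}{\dd\beta}.
\]

\begin{custtheo}{D'}\label{t:D'}
Let~$\beta$ be a cover on a curve~$X$ over~$K$, and let~$\omega$ be a rational differential with $\|\omega\|<+\infty$ whose poles are among those of~$\beta$.
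Suppose that~$x$ in~$X(K)$ is not a pole of~$\beta$, and that $\rho>0$ is such that no critical value~$b$ in~$K$ satisfies $|b-\beta(x)|<\rho$.
Then, for every $k\ge0$,
\begin{equation}
|\omega^{(k)}(x)|\le\left(|\Lambda(\beta)|\,\rho\right)^{-(k+1)}\|\omega\|.
\end{equation}
\end{custtheo}

Since~$\Lambda(\beta)$ divides~$L(d)$, the case $k=0$ implies Theorem~\ref{t:D}.
It also contains \cite[Theorem~C]{Riv26} in characteristic zero.
Indeed, if $X=\PP^1$ and~$\beta$ has poles at~$\infty$ and at~$z_*$ in~$K$, one may take $\omega=\dd z/(z-z_*)$, which has norm one.

Over~$\C$, the degree causes no loss.

\begin{lemm}\label{l:complex}
Let $X$, $\beta$, $x$, and~$\rho$ be as in Theorem~\ref{t:D'}, but over~$\C$.
For every holomorphic differential~$\omega$ and every $k\ge0$,
\[
|\omega^{(k)}(x)|\le\pi^{-1/2}(k+1)!\,\rho^{-(k+1)}\|\omega\|.
\]
\end{lemm}

\begin{proof}
Some neighborhood of~$x$ is mapped by $t:=\beta-\beta(x)$ biholomorphically onto the disk $\{|t|<\rho\}$.
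Write $\omega=\sum_jc_jt^j\,\dd t$ there.
Integrating over this neighborhood gives $\|\omega\|^2\ge\pi|c_k|^2\rho^{2k+2}/(k+1)$, and $\omega^{(k)}(x)=k!\,c_k$.
\end{proof}

\subsection{The loss due to wild ramification}
The \textsc{Gauss} norm of a polynomial in~$t$ is the largest norm of its coefficients.
It extends multiplicatively to~$K(t)$.

\begin{lemm}\label{l:defect}
Let~$t$ be a cover on a curve~$X$ over~$K$, and let~$\xi$ be an extension to~$K(X)$ of the \textsc{Gauss} norm of~$K(t)$.
Then $\|\dd t\|_\xi\ge|\Lambda(t)|$.
Moreover, every~$u$ in~$K(X)$ satisfies $\|\dd u\|_\xi\le|u|_\xi$.
\end{lemm}

\begin{proof}
The point~$\xi$ is of type~II, so it corresponds to a component~$Z$ of the special fiber of a semistable model.
For the second assertion, scale~$u$ so that $|u|_\xi=1$.
Then~$u$ is regular at the generic point of~$Z$, and hence so is~$\dd u$.

The reduction~$\tilde t$ of~$t$ is a nonconstant function on~$Z$.
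Let~$q$ be its inseparable degree.
This is either~$1$ or a power of the residue characteristic, and it is at most~$\deg(t)$.
So~$q$ divides $L(\deg(t))$.
It also divides the residue degree over~$K(t)$ of an extension of~$\xi$ to the \textsc{Galois} closure of $K(X)/K(t)$.
By \textsc{Ostrowski}'s lemma, that residue degree divides the order of the monodromy group.
Hence~$q$ divides~$\Lambda(t)$.

For all but finitely many closed points~$\zeta$ of~$Z$, the model is smooth at~$\zeta$, the function~$t$ is regular at~$\zeta$, and $\tilde t-\tilde t(\zeta)$ vanishes there to order exactly~$q$.
Fix such a point and an \'etale coordinate~$s$ on the model vanishing at it.
The points reducing to~$\zeta$ form the open disk $\{|s|<1\}$, and~$\dd s$ generates the dualizing sheaf near~$\zeta$.
If a rational function has no pole in this disk, then its norm at~$\xi$ is the supremum of the norms of its \textsc{Taylor} coefficients in~$s$.
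Write $t=\sum_na_ns^n$.
The choice of~$\zeta$ gives $|a_q|=1$, and therefore
\[
\|\dd t\|_\xi=|\dd t/\dd s|_\xi\ge|qa_q|=|q|\ge|\Lambda(t)|.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{t:D'}}
Let~$d$ be the degree of~$\beta$, fix~$a$ in~$K$ with $0<|a|<\rho$, and define
\[
t:=\frac{\beta-\beta(x)}a,\qquad
u:=\left(\frac{\dd}{\dd t}\right)^k\frac{\omega}{\dd t}=a^{k+1}\omega^{(k)},\qquad
M:=|\Lambda(\beta)|^{-(k+1)}\|\omega\|.
\]
Note that $\Lambda(t)=\Lambda(\beta)$.
Let~$\xi$ extend the \textsc{Gauss} norm of~$K(t)$.
Lemma~\ref{l:defect} gives $|\omega/\dd t|_\xi\le|\Lambda(\beta)|^{-1}\|\omega\|$.
It also shows that applying $\dd/\dd t$ multiplies~$|\cdot|_\xi$ by at most $|\Lambda(\beta)|^{-1}$.
So $|u|_\xi\le M$.

Let $U^d+c_1(t)U^{d-1}+\cdots+c_d(t)$ be the characteristic polynomial of~$u$ over~$K(t)$.
Extend the \textsc{Gauss} norm to an algebraic closure of~$K(t)$.
Each root of this polynomial then has norm~$|u|_\xi$ for some~$\xi$ as above.
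Hence the \textsc{Gauss} norm of~$c_j$ is at most~$M^j$.

At a point of~$X(K)$ where $|t|\le1$, the cover~$t$ is unramified and~$\omega$ is holomorphic, so~$u$ has no pole.
Thus~$c_j$ has no pole in the closed unit disk, and the maximum principle yields $|c_j(0)|\le M^j$.
As~$u(x)$ is a root of $U^d+c_1(0)U^{d-1}+\cdots+c_d(0)$, it follows that
\[
|a|^{k+1}|\omega^{(k)}(x)|=|u(x)|\le M.
\]
Letting~$|a|$ tend to~$\rho$ completes the proof.\qed

\section{Bounding heights of covers}\label{s:global}

Theorems~\ref{t:A} and~\ref{t:B} are special cases of the next result.
Given a nonempty finite subset~$B$ of~$\Qb$ and~$t$ in $\Qb\setminus B$, let~$\eta_B(t)$ be the height of the projective point with coordinates $((t-b)^{-1})_{b\in B}$.
Equivalently,
\begin{equation}\label{eq:eta}
\eta_B(t)=-\sum_vn_v\log\min_{b\in B}|t-b|_v.
\end{equation}
Let~$\eta(B)$ be the infimum of the real numbers~$\tau$ such that $\eta_B(t)\le\tau$ for infinitely many~$t$.

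\begin{custtheo}{A'}\label{t:A'}
Let~$\beta$ be a cover on a curve~$X$ over~$\Qb$ of genus $g\ge1$, and suppose that~$B$ contains its finite critical values.
Then
\begin{equation}
\hF(X)\le g\left(\log\Lambda(\beta)+\eta(B)-\tfrac12\log\pi\right).
\end{equation}
\end{custtheo}

For $B=\{0,1\}$, one has $\eta_B(t)=h(1-1/t)$.
This vanishes whenever $1-1/t$ is a root of unity, so $\eta(B)=0$ and Theorem~\ref{t:A} follows.
For general~$B$ and a root of unity~$t$ outside~$B$,
\[
\eta_B(t)\le\sum_{b\in B}h(t-b)\le\sum_{b\in B}(h(b)+\log2),
\]
which gives Theorem~\ref{t:B}.

For a \textsc{Belyi} map of degree~$d$, Theorem~\ref{t:A'} yields $12\hF(X)\le12g\log L(d)-6g$.
Inserting this in~\eqref{eq:wilms} and~\eqref{eq:noether} proves Corollary~\ref{c:arakelov}.

The bound is much smaller when the monodromy group is small.

\begin{coro}\label{c:galois}
Let~$X$ be a curve over~$\Qb$ of genus $g\ge2$.
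If~$X$ carries a \textsc{Galois} \textsc{Belyi} map, then $\hF(X)<g\log(84(g-1))$.
If~$X$ is the modular curve of a subgroup of $\mathrm{SL}_2(\Z)$ containing~$\Gamma(N)$, then $\hF(X)<3g\log N$.
\end{coro}

\begin{proof}
In the first case, the monodromy group has order at most $84(g-1)$ by \textsc{Hurwitz}'s bound.
In the second, $j/1728$ is a \textsc{Belyi} map whose monodromy group is a quotient of $\mathrm{SL}_2(\Z/N\Z)$, and so has order at most~$N^3$.
\end{proof}

By \cite{JK09}, the order $g\log N$ is attained by the curves~$X_0(N)$ mentioned in the introduction.

\subsection{Proof of Theorem~\ref{t:A'}}
Fix $\tau>\eta(B)$.
Infinitely many points~$x$ of~$X(\Qb)$ satisfy $\beta(x)\notin B\cup\{\infty\}$ and $\eta_B(\beta(x))\le\tau$.
Each of them defines a linear form
\[
\ell_x(\omega):=\frac{\omega}{\dd\beta}(x)
\]
on $H^0(X,\Omega^1)$.
A nonzero differential has finitely many zeros, so these forms span the dual space.
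Choose $x_1,\ldots,x_g$ among these points so that $\ell_{x_1},\ldots,\ell_{x_g}$ is a basis, and let $\omega_1,\ldots,\omega_g$ be the dual basis.

Set $\kappa_v:=|\Lambda(\beta)|_v^{-1}$ if~$v$ is finite and $\kappa_v:=\pi^{-1/2}$ otherwise, so that
\[
\sum_vn_v\log\kappa_v=\log\Lambda(\beta)-\tfrac12\log\pi.
\]
Theorem~\ref{t:D'} and Lemma~\ref{l:complex}, with $k=0$, give at every place
\[
\|\ell_{x_j}\|_v\le\kappa_v\Big(\min_{b\in B}|\beta(x_j)-b|_v\Big)^{-1}.
\]
Since $\det(\ell_{x_j}(\omega_k))=1$, it follows from \eqref{eq:faltings}, \eqref{eq:hadamard}, and~\eqref{eq:eta} that
\[
\hF(X)\le\sum_{j=1}^g\Big(\sum_vn_v\log\kappa_v+\eta_B(\beta(x_j))\Big)
\le g\left(\log\Lambda(\beta)-\tfrac12\log\pi+\tau\right).
\]
Now let~$\tau$ decrease to~$\eta(B)$.\qed

\subsection{Proof of Theorem~\ref{t:C}}
Let $B$, $m$, and~$H$ be as in~\eqref{eq:mH}, and note that $m\ge1$ because $d\ge2$.
All implied constants below are absolute and effective.
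The function~$y$ comes from a holomorphic differential on a double cover of~$X$, which allows all genera to be treated together.

Choose distinct integers $a_0,a_1,a_2$ in $\{0,\ldots,m+2\}\setminus B$ and a point~$x$ with $\beta(x)=a_0$.
The field $F':=F(x)$ has degree at most~$d$ over~$F$.
Write $S(T):=(T-a_1)(T-a_2)$, and let~$X'$ be the double cover of~$X$ given by
\[
w^2=S(a_0)S(\beta).
\]
It is branched at exactly~$2d$ points, so it is geometrically connected, of genus $g':=2g-1+d\ge1$.
The \textsc{Riemann}--\textsc{Hurwitz} formula for~$\beta$ gives $g'\le m(d-1)$.
On~$X'$, the function~$\beta$ has degree~$2d$ and its finite critical values lie in $B':=B\cup\{a_1,a_2\}$.
The point~$x'$ above~$x$ with $w=S(a_0)$ is defined over~$F'$, and~$\beta$ is unramified there.

Let~$\iota$ be the involution of~$X'$ over~$X$.
For a holomorphic differential~$\omega$ on~$X'$, the function
\[
y_\omega:=w\,\frac{\omega-\iota^*\omega}{\dd\beta}
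\]
is invariant under~$\iota$, so it is a function on~$X$.

\begin{lemm}\label{l:generate}
The functions~$y_\omega$ generate~$\Qb(X)$ over~$\Qb(\beta)$.
\end{lemm}

\begin{proof}
Let~$\Qb(Z)$ be the field they generate over~$\Qb(\beta)$, let~$k$ be its index in~$\Qb(X)$, and let~$g_Z$ be the genus of~$Z$.
Define a double cover~$Z'$ of~$Z$ by the same equation as~$X'$.
Every anti-invariant holomorphic differential on~$X'$ has the form $y_\omega\,\dd\beta/w$.
It is therefore the pullback of an anti-invariant differential on~$Z'$, which is necessarily holomorphic.
Comparing dimensions, and using $g-1\ge k(g_Z-1)$, gives
\[
g-1+d\le g_Z-1+d/k\le(g-1+d)/k.
\]
As $g-1+d>0$, this forces $k=1$.
\end{proof}

The first step is to select~$\omega$.
The orders of vanishing at~$x'$ of the nonzero holomorphic differentials form a set~$I$ of~$g'$ integers in $[0,2g'-2]$.
The linear forms $\ell_k(\omega):=\omega^{(k)}(x')$, for~$k$ in~$I$, are defined over~$F'$ and form a basis of the dual of $H^0(X',\Omega^1)$.
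Let $(\omega_k)_{k\in I}$ be the dual basis.

There are~$d$ embeddings of~$\Qb(X)$ over~$\Qb(\beta)$ into an algebraic closure.
By Lemma~\ref{l:generate}, the differentials~$\omega$ for which two given distinct embeddings agree on~$y_\omega$ form a proper subspace.
A nonzero polynomial of degree at most~$\binom d2$ cannot vanish on $\{0,\ldots,d^2\}^{I}$.
Hence there is
\[
\omega=\sum_{k\in I}c_k\omega_k,\qquad c_k\in\{0,\ldots,d^2\},
\]
such that~$y_\omega$ has~$d$ distinct conjugates.
Then $F'(X)=F'(\beta,y_\omega)$.

The second step is to bound the norms of the~$\omega_k$.
This time, set $\kappa_v:=|L(2d)|_v^{-1}$ if~$v$ is finite and $\kappa_v:=2g'$ otherwise.
Define
\[
\rho_v:=\min\Big\{1,\min_{b\in B'}|a_0-b|_v\Big\},\qquad
N_v:=(\kappa_v/\rho_v)^{2g'},\qquad
\theta_v:=N_v^{g'}\Big\|\bigwedge_{k\in I}\omega_k\Big\|_v.
\]
Then $N_v\ge1$, and Theorem~\ref{t:D'} and Lemma~\ref{l:complex} give $\|\ell_k\|_v\le N_v$ for every~$k$ in~$I$.
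By~\eqref{eq:hadamard}, $\theta_v\ge1$.
In orthonormal coordinates, \textsc{Cramer}'s rule expresses~$\omega_k$ as a vector of cofactors of the matrix of the forms~$\ell_j$, divided by the determinant of that matrix.
The vector has norm at most~$N_v^{g'-1}$, and the determinant has norm $\|\bigwedge_k\omega_k\|_v^{-1}$.
Thus
\begin{equation}\label{eq:cramer}
\|\omega_k\|_v\le\theta_v.
\end{equation}
Moreover,
\[
\sum_vn_v\log(\kappa_v/\rho_v)\le\log L(2d)+\log(2g')+\sum_{b\in B'}h(a_0-b)=O(d+m^2+H).
\]
Together with~\eqref{eq:faltings} and~\eqref{eq:bost} for~$X'$, this yields
\begin{equation}\label{eq:theta}
\sum_vn_v\log\theta_v=2g'^2\sum_vn_v\log(\kappa_v/\rho_v)-\hF(X')=O\left(g'^2(d+m^2+H)\right).
\end{equation}

The last step is to clear denominators.
The polynomial $P(T):=\prod_{b\in B'}(T-b)$ has coefficients in~$F$, so $y:=P(\beta)y_\omega$ also generates~$F'(X)$ over~$F'(\beta)$.
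Set $\varepsilon_v:=1$ if~$v$ is finite and $\varepsilon_v:=2^{m+1}(m+3)^4g'd^2$ otherwise, and define
\[
M_v:=\varepsilon_v\kappa_v\theta_v\prod_{b\in B}\max\{1,|b|_v\}\ge1.
\]
Consider a point of~$X'(\C_v)$ at which~$\beta$ takes a finite value~$t$ outside~$B'$.
Apply Theorem~\ref{t:D'} or Lemma~\ref{l:complex} there to $\omega-\iota^*\omega$, with $k=0$ and with~$\rho$ equal to the distance from~$t$ to~$B'$.
The resulting factor~$\rho^{-1}$ cancels one of the $m+2$ factors of~$|P(t)|_v$.
Bounding~$w$ and the remaining factors by the triangle inequality, and using~\eqref{eq:cramer}, gives at this point
\begin{equation}\label{eq:y}
|y|_v\le M_v\max\{1,|t|_v\}^{m+2}.
\end{equation}

Let $f(T,Y)=Y^d+f_1(T)Y^{d-1}+\cdots+f_d(T)$ be the minimal polynomial of~$y$ over~$F'(\beta)$.
Up to sign, $f_j(t)$ is the $j$-th elementary symmetric function of the values of~$y$ on the fiber of~$X$ above~$t$.
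By~\eqref{eq:y}, the rational function~$f_j$ is therefore a polynomial of degree at most $j(m+2)$.
By~\eqref{eq:y} and \textsc{Cauchy}'s inequalities on the unit disk, every coefficient of~$f$ has norm at most~$M_v^d$ if~$v$ is finite, and at most $(2M_v)^d$ otherwise.
Hence, by~\eqref{eq:theta},
\[
h(f)\le d\Big(\log2+\sum_vn_v\log M_v\Big)=O\left(d\,g'^2(d+m^2+H)\right).
\]
Since $g'\le2(g+d)$, this proves the theorem.\qed

\section{Examples}\label{s:examples}

Both families in this section are hyperelliptic.
Their heights are bounded from below by means of the following lemma.

\begin{lemm}\label{l:twins}
Let~$p$ be an odd prime, and let~$X$ be the curve $y^2=\varphi(z)$ over~$\C_p$, with~$\varphi$ a squarefree polynomial of degree at least~$5$.
Suppose that there are~$q$ disjoint open disks of radius~$R$, each containing exactly two roots of~$\varphi$, at distance~$R'$ from each other.
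Then the minimal skeleton of~$X$ has length at least $2q\log(R/R')$.
\end{lemm}

\begin{proof}
Let~$\alpha$ be a root in one of the disks, and let~$A$ be the \textsc{Berkovich} annulus $\{R'<|z-\alpha|<R\}$.
On~$A$, one has $\varphi=c(z-\alpha)^2(1+u)$ with~$c$ constant and $|u|<1$.
As~$p$ is odd,~$\varphi$ is a square on~$A$.
So the preimage of~$A$ in~$X$ consists of two annuli, each of length $\log(R/R')$.

The complement of~$A$ consists of two closed disks.
Each contains a root of~$\varphi$, and hence has connected preimage.
The skeleta of the two annuli thus lie on a simple closed loop, and every such loop is contained in the minimal skeleton of~$X$.
The~$2q$ annuli obtained in this way are pairwise disjoint.
\end{proof}

\subsection{Belyi curves of large height}\label{ss:large}
For an integer $n\ge3$, consider the polynomial
\[
Q(z):=\frac{(2n+1)!}{n!^2}\int_0^zs^n(1-s)^n\,\dd s
=\frac{(2n+1)!}{n!^2}\sum_{k=n+1}^{2n+1}(-1)^{k-n-1}\binom n{k-n-1}\frac{z^k}k.
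\]
It fixes~$0$ and~$1$, which are its only finite critical points, and has local degree $n+1$ at each of them.
Hence
\[
\varphi(z):=\frac{Q(z)(1-Q(z))}{z^{n+1}(1-z)^{n+1}}
\]
is a squarefree polynomial of degree~$2n$.
The curve~$X_n$ defined over~$\Q$ by $y^2=\varphi(z)$ has genus $n-1$.
Since~$Q$ maps the roots of~$\varphi$ into $\{0,1\}$, the function~$Q(z)$ is a \textsc{Belyi} map on~$X_n$ of degree $4n+2$.

Let~$p$ be a prime with $n<p\le2n$, and write
\[
q:=2n+1-p\quad\text{and}\quad R:=p^{1/q}.
\]
The coefficient of~$z^p$ in~$Q$ is a $p$-adic unit, and every other nonzero coefficient has $p$-adic norm~$1/p$.
On the circle $|z|_p=R$, the terms of degrees~$p$ and $2n+1$ thus have norm~$R^p$, and all other terms are smaller.
After rescaling the source by an element of norm~$R$ and the target by an element of norm~$R^p$, the polynomial~$Q$ reduces to
\[
z^p(c+c'z^q),\qquad cc'\ne0.
\]
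This reduction has~$q$ simple nonzero roots, because $1\le q<p$.

These roots correspond to~$q$ disjoint open disks of radius~$R$ contained in the circle $|z|_p=R$.
The polynomial~$Q$ maps each disk bijectively onto $\{|t|_p<R^p\}$, multiplying distances by~$R^{p-1}$.
As $R>1$, each disk contains exactly one preimage of~$0$ and one preimage of~$1$, and neither of these is~$0$ or~$1$.
So each disk contains exactly two roots of~$\varphi$, at distance $R^{1-p}$.

By Lemma~\ref{l:twins}, the minimal skeleton of~$X_n$ over~$\C_p$ has length at least $2qp\log R=2p\log p$.
Then~\eqref{eq:skeleton} and the prime number theorem give
\[
\Delta(X_n)\ge2\sum_{n<p\le2n}p\log p=(3+o(1))n^2.
\]
By~\eqref{eq:wilms} and $e(X_n)\ge0$,
\[
\hF(X_n)\ge\left(\tfrac14-o(1)\right)n^2.
\]
Taking $n=\lfloor(d-2)/4\rfloor$ proves the lower bound in Corollary~\ref{c:order}.
The upper bound follows from Theorem~\ref{t:A}, together with $g\le(d-1)/2$ and $\log L(d)\sim d$.

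\subsection{Covers with a branch point of large height}\label{ss:branch}
Let $n\ge4$ be prime to~$3$, let~$k$ be a positive integer, and write $b:=1+3^k$.
The curve~$X$ defined by
\[
y^2=(z^n-1)(z^n-b)
\]
has genus $g=n-1$.
The cover~$z^n$ on~$X$ has degree~$2n$ and finite critical values $0$, $1$, and~$b$, so $H=\log b$.

Over~$\C_3$, the map~$z^n$ sends the open disk of radius one about each $n$-th root of unity isometrically onto the open disk of radius one about~$1$.
Lemma~\ref{l:twins} therefore applies with $q=n$, $R=1$, and $R'=3^{-k}$.
It gives $\Delta(X)\ge2nk\log3\ge2g(H-\log2)$, and~\eqref{eq:wilms} yields
\[
\hF(X)\ge g\left(\tfrac16H-2\right).
\]
Thus the term~$gH$ in Theorem~\ref{t:B} can be improved by at most a constant factor.

\end{document}
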